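# The quantization–dequantization correspondence over a smooth base, and Xu's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivezzi and Schnitzer proved that quantization of (co)Poisson Hopf algebras is an equivalence of categories, and asked for an extension to Lie bialgebroids. We prove this extension. Over any smooth manifold or smooth affine variety, formal Lie bialgebroids with a given base Poisson structure are equivalent to quantum groupoids over the corresponding star product. In particular, every Lie bialgebroid admits a quantization, as conjectured by Xu.

## 1. Introduction

### Previous results

Let $k$ be a field of characteristic $0$. Etingof and Kazhdan [EK] quantized and dequantized Lie bialgebras. Pulmann and Ševera [PS] quantized Poisson Hopf algebras by universal formulas. Rivezzi and Schnitzer [RS] constructed mutually inverse quantization and dequantization functors for (co)Poisson Hopf monoids in filtered symmetric monoidal categories with enough (co)kernels.

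In these equivalences the base is the ground ring. The correspondence for Lie bialgebroids and their Lie–Rinehart counterparts is left open in [RS, §5, item 3].

Over a nontrivial base, even the existence of quantizations is a conjecture of Xu [X1, X2]. To my knowledge, the known cases are the following:

- the base is a point [EK];
- the tangent bialgebroid of a Poisson manifold, by Kontsevich [Ko];
- regular triangular Lie bialgebroids [X2], and then all triangular ones, by Calaque [Ca];
- special families, such as those of [DM] and the special Hopf algebroids in [PS].

Morand [Mo] found a potential obstruction to quantization by a certain class of universal graph formulas. We do not claim formulas of that class.

### Definitions

Throughout, $R$ is either a smooth finitely generated commutative $k$-algebra, or $C^\infty(M)$ for a manifold $M$, with $k=\mathbb R$ or $\mathbb C$. Put $\Theta=\operatorname{Der}_kR$ and $T=\Lambda_R\Theta$. Let $\mathcal D=U(\Theta)$ be the algebra of differential operators.

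Modules over $k[[\hbar]]$ are topologically free in each degree, and sums and tensor products are completed. For a complex $V$ of such modules, put
$$h(V)=H(V/\hbar V),\qquad \beta[v]=[\hbar^{-1}dv]\quad\text{(the Bockstein differential).}$$

A *Lie bialgebroid* is a dg Gerstenhaber structure on $\Lambda_RL$, where $L$ is a projective $R$-module. For vector bundles this is the usual notion [X2, §2]. We allow infinite rank.

A *formal Lie bialgebroid* is a dg Gerstenhaber algebra $E$ over $k[[\hbar]]$ whose underlying graded $R[[\hbar]]$-algebra is isomorphic to $(\Lambda_RL)[[\hbar]]$, with $L$ projective and $d\equiv0\pmod\hbar$. Its *classical limit* is the Lie bialgebroid $(h(E),\beta)$.

Such an $E$ induces a Poisson structure on the base. Let $\rho:E\to T[[\hbar]]$ be the anchor, which is the unique map of Gerstenhaber algebras equal to the identity in degree $0$. Applying $d$ to $[a,b]=0$ shows that $[da,b]$ is a skew biderivation of $R[[\hbar]]$. So $\rho(da)=d_\pi a$ for a unique $\pi\in\hbar T^2[[\hbar]]$, where $d_\pi$ is the bracket with $\pi$. Polyvectors of positive degree are determined by their brackets with functions, so the Leibniz rule gives $\rho d=d_\pi\rho$. Then $d^2=0$ gives $[\pi,\pi]=0$.

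Write $T_\pi=(T[[\hbar]],d_\pi)$. Let $\mathrm{LBA}(\pi)$ be the category of formal Lie bialgebroids inducing $\pi$, with morphisms equal to the identity in degree $0$.

Let $A=(R[[\hbar]],*)$ be a bidifferential star product with unit $1$. A *quantum groupoid* over $A$ is a topologically free left $A$-bialgebroid $(\mathcal H,s,t,\Delta,\varepsilon)$ with $\mathcal H/\hbar\cong U(L)$, for a Lie–Rinehart algebra $L$ projective over $R$ [X2, CG]. These form a category $\mathrm{QUE}(A)$, with morphisms equal to the identity on $A$.

The *classical limit* of $\mathcal H$ is $L$ with the differential
$$a\mapsto \frac{t(a)-s(a)}{\hbar},\qquad x\mapsto (\Delta^1x)^{21}-\Delta^1x,\qquad \Delta^1x=\frac{\Delta x-x\otimes1-1\otimes x}{\hbar},\tag{1}$$
computed on lifts and reduced modulo $\hbar$. Up to an overall sign convention, this is Xu's classical limit.

### Results

**Theorem 1.** There is a bijection between gauge classes of Poisson structures $\pi\in\hbar T^2[[\hbar]]$ and gauge classes of star products $A$ with the following property. Whenever $\pi$ corresponds to $A$, there are mutually inverse equivalences of categories
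$$\mathcal Q:\mathrm{LBA}(\pi)\rightleftarrows\mathrm{QUE}(A):\mathcal{DQ}$$
that preserve classical limits, up to natural isomorphism.

**Corollary 2 (Xu's conjecture).** Every Lie bialgebroid over $R$ is the classical limit of a quantum groupoid.

A bijection between Poisson structures and star products is Kontsevich's theorem. The new statements are the equivalence of categories and the corollary.

For $R=k$, Theorem 1 is the quantization–dequantization correspondence for quasi-conilpotent coPoisson Hopf algebras [EK], [RS, §4.1]. Over a general base we treat only this enveloping case, and we do not treat module categories.

### Method and credits

Both categories are identified with homotopy categories of algebras mapping to a fixed target. The target is $T_\pi$ on the classical side and the Hochschild complex of $A$ on the quantum side. This identification, Theorem 16, is the main step. The Hopf algebra correspondence and formality then match the two targets.

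Dequantizing the bar construction of Hochschild cochains is Tamarkin's idea [Ta], and our formality argument follows [DTT]. Regarding a Lie bialgebroid as a shifted coisotropic structure, which motivates the approach, is due to Safronov [Sa]. We also use Deligne's décalage and Roiter's dictionary between corings and dg tensor algebras.

## 2. The correspondence for cofree Hopf algebras

### Conventions

By the perturbation lemma, a complex $V$ over $k[[\hbar]]$ is homotopy equivalent to $h(V)[[\hbar]]$ with a differential divisible by $\hbar$. We use the following standard facts freely.

- Isomorphisms and quasi-isomorphisms are detected modulo $\hbar$, and $h^n(V)=0$ implies $H^n(V)=0$.
- If $h(V)$ lies in one degree, then $H(V)$ is topologically free with reduction $h(V)$.
- Kernels are topologically free, and surjections split.
- A topologically free $A$-module with projective reduction is a summand of a completed free $A$-module. This follows by lifting an idempotent.

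Bar and cobar constructions ignore units. Thus $\operatorname{Bar}V=T^c(V[1])$, with projection $\mathrm{pr}$ onto $V[1]$. We write $V_+=k\oplus V$ for the unitalization over $k$, so that $R_+\cong k\times R$.

A *brace algebra* [GV] is a dg algebra $V$ with a dg bialgebra structure on $\operatorname{Bar}V$ whose product has zero components $V[1]^{\otimes p}\otimes V[1]^{\otimes n}\to V[1]$ for $p\ge2$. The components with $p=1$ are the braces $u\{v_1,\dots,v_n\}$, of degree $-n$, with $u\{\}=u$. They satisfy
$$(uu')\{v_1,\dots,v_n\}=\sum_i\pm\, u\{v_1,\dots,v_i\}\,u'\{v_{i+1},\dots,v_n\},\tag{2}$$
$$\begin{aligned}d(u\{v_1,\dots,v_n\})={}&\pm(du)\{v_1,\dots,v_n\}+\sum\pm u\{\dots,dv_i,\dots\}\pm v_1\,u\{v_2,\dots,v_n\}\\&+\sum\pm u\{\dots,v_iv_{i+1},\dots\}\pm u\{v_1,\dots,v_{n-1}\}\,v_n,\end{aligned}\tag{3}$$
$$u\{v\}\{w\}=\pm u\{v\{w\}\}\pm u\{v,w\}\pm u\{w,v\}.\tag{4}$$
The signs are universal. We normalize them so that, in a Hochschild complex with its usual differential and cup product, $x\{v\}=x\circ v$ when $|x|=1$.

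Over $k$ or $k[[\hbar]]$, define two categories:

- $\mathcal B$ consists of dg bialgebras whose graded coalgebra is $T^c(V[1])$;
- $\mathcal L$ consists of dg Lie bialgebras whose graded Lie coalgebra is the cofree conilpotent one, $\mathrm{Lie}^c(V[1])$.

Morphisms are all dg (Lie) bialgebra maps. In both cases $V[1]$ is a dg Lie algebra, and $V$ is an $A_\infty$-algebra, respectively a $C_\infty$-algebra. A morphism is a *weak equivalence* if its linear part $V\to V'$ is a quasi-isomorphism. For an object $B$ we write $h(B)=h(V)$, with its product, bracket and Bockstein.

We need two cobar constructions. Their generators $\langle z\rangle$ will be called *blocks*.

**(W1)** For $K\in\mathcal B$, the cobar construction $W(K)=\bigoplus_{n\ge1}(\overline K[-1])^{\otimes n}$ is a brace algebra. One has $\langle z\rangle\{v\}=\pm z\cdot v$, where $K$ acts by diagonal left multiplication, and $\langle z\rangle\{v_1,\dots,v_n\}=0$ for $n\geq2$. The other braces follow from (2). The unit $K\to\operatorname{Bar}W(K)$ is a bialgebra map [Ka], [Yo, §2].

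**(W2)** For a dg Gerstenhaber algebra $G$, the Harrison complex $\operatorname{Harr}G$ lies in $\mathcal L$. Its bracket is the unique compatible one for which $\mathrm{pr}$ is a Lie map [DTT, §1.2]. For $\mathfrak g\in\mathcal L$, the cobar construction $W(\mathfrak g)=S^{\ge1}(\mathfrak g[-1])$ is a dg Gerstenhaber algebra under the Schouten bracket.

The counit $W(\operatorname{Harr}G)\to G$ preserves brackets because $\mathrm{pr}$ does. The unit $\mathfrak g\to\operatorname{Harr}W(\mathfrak g)$ also preserves brackets: by induction on word length, its defect is killed by the cobracket, and it is also killed by $\mathrm{pr}$.

In both cases the units are weak equivalences and the counits are quasi-isomorphisms [LV, Ch. 11].

### The Hopf algebra correspondence

Let $\mathsf H$ be the prop of Hopf algebras with invertible antipode, filtered by powers of the ideal generated by $m-m^{\rm op}$. Let $\mathsf P$ be the prop of Poisson Hopf algebras, graded by the number of brackets $p$.

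Pulmann and Ševera [PS] construct a morphism $q:\mathsf H\to\widehat{\mathsf P}$; their formal parameter counts brackets. It fixes the unit and counit. It fixes $m,\Delta,S$ modulo terms containing a bracket, and $q(m-m^{\rm op})=p+O(p^2)$.

**Proposition 3.** The map $q:\widehat{\mathsf H}\to\widehat{\mathsf P}$ is a filtered isomorphism.

*Proof.* We use the argument of Enriquez and Etingof [EE]. The Hopf operations and the class of $m-m^{\rm op}$ generate $\operatorname{gr}\mathsf H$, and they satisfy the Poisson Hopf axioms. This gives a surjection $\sigma:\mathsf P\to\operatorname{gr}\mathsf H$ with $\operatorname{gr}(q)\circ\sigma=\mathrm{id}$. Hence $\operatorname{gr}(q)$ is bijective. ∎

Incidentally, this gives a correspondence as in [RS] without any assumption on kernels or cokernels. We need the following form of Tamarkin's application of it.

**Proposition 4.** There is an equivalence $\mathcal B\simeq\mathcal L$, compatible with extension of scalars, with these properties.

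1. It preserves the dg Lie algebra $V[1]$ and the product on $h(V)$.
2. The operations on either side are universal multilinear expressions in the operations on the other side.
3. It is defined on the underlying graded objects, and it transports biderivations linearly. In particular it transports the differential.

*Proof.* Filter $K\in\mathcal B$ by word length. Its antipode exists by conilpotency. Since $\operatorname{gr}K$ is the shuffle Hopf algebra, the commutator lowers the filtration. The series of Proposition 3 are therefore finite on each filtration step. They give a dg Poisson Hopf algebra $P$ with the same filtered complex and the same associated graded Hopf algebra.

As $P$ is commutative, the convolution logarithm $\log(\mathrm{id})$ kills decomposables. It is the identity on $V[1]$. So the coalgebra map $P\to T^c(V[1])$ with projection $\mathrm{pr}\circ\log(\mathrm{id})$ is an isomorphism onto the shuffle Hopf algebra.

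The shuffle algebra is the enveloping coalgebra of $\mathrm{Lie}^c(V[1])$. Passing to indecomposables identifies its dg Poisson Hopf structures with dg Lie bialgebra structures on $\mathrm{Lie}^c(V[1])$, and likewise for morphisms [RS, §4.1.2].

Conversely, a Poisson Hopf bracket on the shuffle algebra lowers word length, so $q$ applies. The resulting coalgebra is identified with $T^c(V[1])$ by the map induced by $\mathrm{pr}$. The two constructions are inverse by Proposition 3, and properties 2 and 3 are immediate.

On $V[1]^{\otimes2}$, terms with at least two brackets land in word length $0$ and in $\ker\varepsilon$, so they vanish. Thus the two brackets on $V[1]$ agree. The product on cohomology is the first differential of the word-length spectral sequence, from length $2$ to length $1$, so it is also preserved. ∎

## 3. Koszul objects

Let $X$ be an object of $\mathcal B$ or $\mathcal L$ over $k[[\hbar]]$, with an identification $h^0(X)=R$. Call $B\to X$ *Koszul* if

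- $h^0(B)\to R$ is an isomorphism,
- $h^1(B)$ is projective over $R$, and
- $\Lambda_Rh^1(B)\to h(B)$ is an isomorphism.

Let $\mathcal K(X)$ be the category of Koszul objects over $X$, localized at the weak equivalences. The functor $h$ descends to $\mathcal K(X)$.

**Lemma 5.** A weak equivalence $w:X\to Y$ induces, by composition, an equivalence $w_*:\mathcal K(X)\to\mathcal K(Y)$ that commutes with $h$.

*Proof.* By Proposition 4 we may work in $\mathcal B$. We use Brown's factorization argument.

Suppose first that the linear part of $w$ is surjective, with acyclic kernel $Z$. After a coalgebra automorphism of $X$, the map $w$ has no higher components. Then $X$ is the product of $Y$ and $T^c(Z[1])$ in conilpotent graded coalgebras.

Hence, for any $B\to Y$, the pullback $B\times_YX$ is cofree on $(V_B\oplus Z)[1]$. It inherits a differential and a product from its universal property. Pullback is right adjoint to $w_*$. The counit of this adjunction is a weak equivalence because $Z$ is acyclic, and the unit is one by two-out-of-three. So $w_*$ is an equivalence.

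In general, extend the operations of $Y$ to $V_Y\otimes k[t,dt]$ to obtain a path object $Y^I$. Put $X'=X\times_YY^I$, using evaluation at $0$. The projection $p:X'\to X$ and evaluation at $1$, $r:X'\to Y$, are weak equivalences with surjective linear parts. Constant paths give a map $j$ with $pj=\mathrm{id}$ and $rj=w$. Therefore $w_*=r_*j_*$ is an equivalence. ∎

## 4. Formality and twisting

Let $C$ be the brace algebra of normalized polydifferential Hochschild cochains of $R$. By the Hochschild–Kostant–Rosenberg theorem, $H(C)=T$. For a star product $A$, let $C_A$ be $C[[\hbar]]$ with the Hochschild differential and cup product of $A$.

We will use a Künneth formula that follows from the Eilenberg–Moore spectral sequence.

**(K)** Let $W_0\to R_+$ be a quasi-isomorphism of unital dg algebras. Let $M$ be a semifree $W_0$-bimodule whose cohomology is a projective $R$-module on each side. Then $H(M^{\otimes_{W_0}p})=H(M)^{\otimes_Rp}$ for $p\geq 1$. Likewise, if $W_0$ is commutative and $M$ is a semifree module with projective cohomology, then $H(S^p_{W_0}M)=S^p_RH(M)$.

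The next result is the theorem of [DTT]. We include a proof because we need it for the particular structure given by Proposition 4.

**Proposition 6.** Let $\mathfrak c\in\mathcal L$ correspond to $\operatorname{Bar}C$. Over $k$, there is a zigzag of weak equivalences between $\operatorname{Harr}T$ and $\mathfrak c$.

*Proof.* The differential and bracket of $\mathfrak c$ have components $m_n$ and $l_{pq}$. These are operations on $C$ of degrees $2-n$ and $1-p-q$.

Let $\mathfrak x$ be the span of the words in $R\oplus\Theta$ with at most one letter from $\Theta$. It is a dg Lie subbialgebra of $\operatorname{Harr}T$. We claim that it is also one of $\mathfrak c$, with the same structure.

The spaces $R$ and $\Theta$ are the cocycles of $C$ in degrees $0$ and $1$, and there are no nonzero coboundaries in these degrees. So $m_1,m_2,l_{11}$ agree on $\mathfrak x$ with those of $T$, by Proposition 4(1).

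Modulo shuffles, a word with one letter from $\Theta$ is a combination of words beginning with that letter. By degree, only two higher components can be nonzero. By Proposition 4(2) they have the form
$$m_3(X,a,b)=\alpha X(a)b+\alpha' aX(b),\qquad l_{12}(X;Y,a)=\mu XYa+\nu YXa,$$
for $X,Y\in\Theta$ and $a,b\in R$. The constants do not depend on $R$. We compute them in $k[x,y]$, with $X=\partial_x$ and $Y=\partial_y$, evaluating at the origin.

The relation $d^2=0$ gives
$$m_3(X,a,b)c\pm m_3(aX,b,c)\pm m_3(X,ab,c)\pm m_3(X,a,bc)=0.$$
Taking $(a,b,c)=(x,1,1)$ and then $(1,1,x)$ shows that odd multiples of $\alpha$ and of $\alpha'$ vanish. So $\alpha=\alpha'=0$.

Since $d$ is a derivation of the bracket, we then have
$$l_{12}(X;Y,a)\,b\pm l_{12}(X;aY,b)\pm l_{12}(X;Y,ab)=0.$$
Taking $(a,b)=(y,x)$ gives $\mu+\nu=0$. Taking $(a,b)=(x,y)$ then gives $\mu=0$. This proves the claim.

We obtain maps of dg Gerstenhaber algebras $T\leftarrow W(\mathfrak x)\to W(\mathfrak c)$, where $W(\mathfrak x)=S^{\geq1}(\mathfrak x[-1])$. Grade $W(\operatorname{Harr}T)$ by *weight*, the sum of the degrees of all letters. In weights $0$ and $1$ it coincides with $W(\mathfrak x)$, so these parts of $W(\mathfrak x)$ have cohomology $R$ and $\Theta[-1]$.

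Moreover, $W(\mathfrak x)_+$ is the symmetric algebra of its weight-one part over its weight-zero part. The weight-one part is semifree, as one sees by filtering by the length of the block of weight one. By (K), $W(\mathfrak x)\to T$ is a quasi-isomorphism.

The other map induces an algebra map $T\to H(C)=T$ that is the identity in degrees $0$ and $1$. So it too is a quasi-isomorphism. The required zigzag is
$$\operatorname{Harr}T\leftarrow\operatorname{Harr}W(\mathfrak x)\to\operatorname{Harr}W(\mathfrak c)\leftarrow\mathfrak c.\qquad∎$$

**Lemma 7.** Let $K\in\mathcal B$ correspond to $\operatorname{Harr}G$, and let $x\in G[1]$. The commutator $[x,-]$ on $K$ corresponds to $\operatorname{ad}_x$ on $\operatorname{Harr}G$.

*Proof.* Their difference is a biderivation $\theta_x$ of $\operatorname{Harr}G$ that vanishes on $G[1]$. By Proposition 4(3) it depends only on the graded Lie algebra $G[1]$. So the components of $\mathrm{pr}\,\theta_x$ are universal multilinear Lie polynomials.

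Let $y\in G[1]$ have degree $0$, and let $v$ be a word. Since $\theta_x$ is a derivation and $\mathrm{pr}$ is a Lie map,
$$\mathrm{pr}\,\theta_x[y,v]=[y,\mathrm{pr}\,\theta_xv].$$
On the other hand, $\operatorname{ad}_y$ acts on words letter by letter, and it is a derivation of every Lie polynomial. Hence
$$[y,\mathrm{pr}\,\theta_xv]=\mathrm{pr}\,\theta_{[y,x]}v+\mathrm{pr}\,\theta_x[y,v].$$
Thus $\mathrm{pr}\,\theta_{[y,x]}=0$ in every graded Lie algebra. Take the free Lie algebra on $x$ and the letters of $v$, and adjoin a derivation $y$ with $[y,x]=x$. It follows that the Lie polynomials vanish. ∎

**Proposition 8.** There is a bijection between gauge classes of $\pi$ and of $A$ with this property: for corresponding $\pi$ and $A$, the object of $\mathcal B$ associated with $\operatorname{Harr}T_\pi$ is joined to $\operatorname{Bar}C_A$ by weak equivalences inducing the identity on $h^0=R$.

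*Proof.* Transport the zigzag of Proposition 6 to $\mathcal B$. Its linear parts are quasi-isomorphisms of dg Lie algebras. They therefore induce bijections on gauge classes of Maurer–Cartan elements divisible by $\hbar$ (the Goldman–Millson theorem, in the form of [Ye]). At the two ends, these elements are Poisson structures and star products. This defines the bijection.

For $K\in\mathcal B$ over $k$, a Maurer–Cartan element $\gamma$ is primitive. So $K^\gamma=(K[[\hbar]],\,d+[\gamma,-])$ lies in $\mathcal B$. A weak equivalence $f:K\to K'$ induces a weak equivalence $K^\gamma\to K'^{f\gamma}$. A gauge transformation $e^\xi$ from $\gamma$ to $\gamma'$ induces an isomorphism $\exp[\xi,-]:K^\gamma\to K^{\gamma'}$, equal to the identity modulo $\hbar$.

We may therefore twist the whole zigzag. At one end, twisting $\operatorname{Bar}C$ adds $[\gamma,-]$ to the Hochschild differential and $\gamma\{-,-\}$ to the cup product. This gives $\operatorname{Bar}C_A$. By Lemma 7, the other end corresponds to $\operatorname{Harr}T_\pi$. ∎

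## 5. Quantum groupoids as brace algebras

Let $\mathcal H$ be a quantum groupoid, with bimodule structure $a\,u\,b=s(a)t(b)u$. Put $N=\ker\varepsilon$. Its normalized cobar construction is $\Omega\mathcal H=T_A(N)$, with $N$ in degree $1$ and
$$da=t(a)-s(a),\qquad dx=1\otimes x-\Delta x+x\otimes1.$$
This is a brace algebra [Ca, CCQ]. For $x\in N$, the operation $x\{-\}$ is the anchor action on $A$ and diagonal left multiplication on $N^{\otimes_An}$. Also $u\{v_1,\dots,v_n\}=0$ for $n>|u|$. The other braces follow from (2).

The same construction applies over $k$. For the symmetric coalgebra $S_RL$, with $L$ projective, the Koszul map $\Omega(S_RL)\to\Lambda_RL$ is a quasi-isomorphism of dg algebras.

Call a dg algebra $T_R(N)$ with $d|_R=0$ a *PBW algebra* if $N$ has an exhaustive filtration by sub-bimodules $0=N_0\subset N_1\subset\cdots$ such that
$$dN_i\subset\sum_{j+l=i}N_jN_l,\qquad \operatorname{gr}T_R(N)\cong\Omega(S_RL)\quad\text{with $L$ projective}.$$
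In that case $H^1=N_1=L$.

By Rinehart's theorem [Ri], $\Omega U(L)$ is a PBW algebra. Its spectral sequence degenerates because $\Lambda_RL$ is generated by classes of cocycles. So $h(\Omega\mathcal H)=\Lambda_RL$, with the Schouten bracket. The class of a $2$-cocycle is its antisymmetrization, so the Bockstein is given by (1). Thus **$h(\Omega\mathcal H)$ is the classical limit of $\mathcal H$.**

**Lemma 9.** A map of PBW algebras that is the identity on $R$ and an isomorphism on $H^1$ is an isomorphism.

*Proof.* The map $-d:N\to N\otimes_RN$ is coassociative. Passing to the associated graded shows that $N_i$ is the kernel of its iterate $N\to N^{\otimes(i+1)}$. So the given map is filtered. The iterated coproduct embeds $S^iL$ in $L^{\otimes i}$, so on $\operatorname{gr}_i$ the map is the $i$-th symmetric power of the map on $H^1$. ∎

Say that a brace algebra $E$ is *of enveloping type over $A$* if

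- $E=T_A(N)$ as a unital graded algebra, where $N=E^1$;
- $E/\hbar$ is a PBW algebra;
- $u\{v_1,\dots,v_n\}=0$ for $n>|u|$, and $x\{1\}=0$ for $x\in N$.

Morphisms are brace algebra maps equal to the identity on $A$.

**Proposition 10.** The functor $\Omega$ is an equivalence from $\mathrm{QUE}(A)$ to the category of brace algebras of enveloping type over $A$.

*Proof.* We construct the inverse. Let $a,a'\in A$, $x,y\in N$ and $v,w\in E$. Write $dx=-x'x''$, with the summation suppressed. Identities (2)–(4) and the vanishing condition give
$$(da)\{v\}=va-av,\qquad (axa')\{v\}=a\,x\{v\}\,a',\tag{5}$$
$$x\{vw\}=x\{v\}w+v\,x\{w\}+x'\{v\}x''\{w\},\tag{6}$$
$$x\{da\}=d(x\{a\})+xa+x'x''\{a\}-ax-x'\{a\}x'',\tag{7}$$
$$x\{dy\}=d(x\{y\})+xy+x'x''\{y\}+yx+x'\{y\}x'',\tag{8}$$
$$(x\{y\})\{v\}=x\{y\{v\}\}.\tag{9}$$
Juxtaposition denotes the product of $E$. The universal signs can be checked in a Hochschild complex.

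*The coring.* Let $\mathcal H=Ae\oplus N$ be the bimodule with $ea=ae+da$. Define
$$\Delta e=ee,\qquad \Delta x=ex+xe-dx,\qquad \varepsilon(ae+x)=a.$$
The Leibniz rule makes these bimodule maps, and $d^2=0$ gives coassociativity. So $\mathcal H$ is an $A$-coring. The algebra $\widetilde E=T_A(\mathcal H)$ is generated by $E$ and $e$, subject to $ea-ae=da$.

*An action of $\mathcal H$ on $\widetilde E$.* For $v\in E$ put $(ae+x)\triangleright v=av+x\{v\}$. By (5), $u\mapsto u\triangleright v$ is a bimodule map $\mathcal H\to\widetilde E$. By (6) and $x\{1\}=0$, this defines a unital homomorphism from $E$ to the convolution algebra $\operatorname{Hom}_{A\text{-}A}(\mathcal H,\widetilde E)$.

Extend it to $\widetilde E$ by $u\triangleright e=u$. The relation $ea-ae=da$ is respected: at $u=e$ by definition, and at $u=x$ by (7). Thus
$$u\triangleright(vw)=(u_{(1)}\triangleright v)(u_{(2)}\triangleright w)\qquad(v,w\in\widetilde E).\tag{10}$$

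*The product.* For $u,u'\in\mathcal H$ put $u\cdot u'=u\triangleright u'$. The element $e$ is a two-sided unit. We claim that
$$\Delta(u\cdot u')=u\triangleright\Delta u',\qquad (u\cdot u')\triangleright v=u\triangleright(u'\triangleright v).\tag{11}$$
Both identities are left $A$-linear in $u$ and trivial for $u=e$. For $u'=ae$, both follow from (10). For $u=x$ and $u'=y$ in $N$, expanding the first identity by (10) gives exactly (8).

By the first identity and (10), the elements $v$ satisfying the second identity for all $u,u'$ form a subalgebra. It contains $e$ by definition, and it contains $E$ by (9). This proves (11). So the product is associative and $\Delta$ is multiplicative.

*The remaining axioms.* Put $s(a)=ae$ and $t(a)=ea$. Then $s(a)\cdot u=au$ and $t(a)\cdot u=ua$. Computing $u\triangleright(eae)$ in two ways by (10) gives Takeuchi's condition
$$u_{(1)}\cdot t(a)\otimes u_{(2)}=u_{(1)}\otimes u_{(2)}\cdot s(a).$$
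Finally, $\varepsilon(u)=u\triangleright1$, so (11) gives
$$\varepsilon(u\cdot u')=\varepsilon(u\cdot s(\varepsilon u'))=\varepsilon(u\cdot t(\varepsilon u')).$$
Hence $\mathcal H$ is a bialgebroid, and $\Omega\mathcal H=E$.

Modulo $\hbar$ we have $s=t$, and the primitive elements $L=h^1(E)$ form a Lie–Rinehart algebra. The induced bialgebroid map $U(L)\to\mathcal H/\hbar$ is an isomorphism by Lemma 9. The construction is functorial and inverse to $\Omega$. ∎

The brace algebra $C_A$ is of enveloping type, because its reduction is $C=\Omega\mathcal D$.

**Lemma 11.** Every $E$ of enveloping type over $A$ has a unique morphism to $C_A$.

*Proof.* Braces with elements of $A$ force the morphism to be
$$x_1\cdots x_n\longmapsto\big((a_1,\dots,a_n)\mapsto x_1\{a_1\}*\cdots*x_n\{a_n\}\big).$$
By (5), (6) and (9), this is a brace map to the normalized Hochschild complex of $A$. It remains to show that each coefficient $D_n$ of $x\{-\}=\sum_n\hbar^nD_n$ is a differential operator.

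We use induction on $n$, and then on the PBW degree $i$ of $x$ modulo $\hbar$. If $i=0$, then $x\in\hbar N$ and the induction on $n$ applies.

Otherwise, modulo $\hbar^{n+1}$ we can write $-dx$ as a finite sum $\sum x'x''$ in which each $x''$ has PBW degree less than $i$ modulo $\hbar$. Take the coefficient of $\hbar^n$ in (6), with $v=a$ and $w=b$ in $R$. It shows that $b\mapsto D_n(ab)-aD_n(b)$ is a differential operator whose order is bounded independently of $a$. Hence $D_n\in\mathcal D$. ∎

## 6. A filtration on the cobar construction

We treat the associative and commutative cases together. Brackets and braces play no role in this section.

Let $S$ be an algebra concentrated in degree $0$. Let $B$ be the bar construction of an $A_\infty$-algebra $V$, or the Harrison complex of a $C_\infty$-algebra $V$. Let $f:B\to\operatorname{Bar}S$, respectively $f:B\to\operatorname{Harr}S$, be a morphism with surjective linear part. Put $J=\ker f$ and $W=W(B)$.

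Call a block $\langle z\rangle$ *marked* if $z\in J$. Let $F^pW$ be spanned by the products with at least $p$ marked blocks, with $F^pW=W$ for $p\le0$. This is a multiplicative filtration by subcomplexes, and it commutes with reduction modulo $\hbar$. Define
$$W'=\bigoplus_nF^nW^n,\qquad W''=\bigoplus_nF^{n+1}W^n,$$
$$\operatorname{Dec}B=\{u\in W':du\in W'\},\qquad E(B)=\operatorname{Dec}B/(W''+dW'').$$
Then $E(B)$ is a dg algebra with $E(B)^p=H^p(\operatorname{gr}^pW)$. Since $\operatorname{gr}^0W$ is the cobar–bar resolution of $S$, we have $E(B)^0=S$.

Suppose that $V$ is a nonnegatively graded dg algebra and $f$ is the projection onto $V^0=S$. Then the counit $c:W\to V$ kills $W''$, so it induces a dg algebra map $c:E(B)\to V$.

**Lemma 12.** Suppose that, for all $p\geq0$,
$$H^n(\operatorname{gr}^pW)=0\ \ (n\ne p),\qquad H^n(F^pW)=0\ \ (n<p).\tag{12}$$
Then $W\leftarrow\operatorname{Dec}B\to E(B)$ are quasi-isomorphisms.

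*Proof.* By definition, $H^n(\operatorname{Dec}B)$ is the image of $H^n(F^n)\to H^n(F^{n-1})$. This map is onto because $H^n(\operatorname{gr}^{n-1})=0$. Also $H^n(F^{n-1})=H^n(W)$, because $W/F^{n-1}$ has cohomology only in degrees at most $n-2$. This settles the left map.

For the right map, we show that $W''+dW''$ is acyclic. Any cocycle of degree $n$ in it is cohomologous to a cocycle in $F^{n+1}W^n$. By (12), the latter is the differential of an element of $F^{n+1}W^{n-1}\subset W''$. ∎

**Proposition 13.** Work over $k$, with $S=R$. Suppose that $H(V)=\Lambda_RL$ with $L$ projective, and that $H(f)$ is the projection onto $R$. Then (12) holds. Moreover:

- in the commutative case, $E(B)=\Lambda_RL$ with zero differential;
- in the associative case, $E(B)$ is a PBW algebra.

*Proof.* **Step 1: $V=\Lambda_RL$, and $f$ is the projection.** Put $W_0=(\operatorname{gr}^0W)_+\simeq R_+$ and $M=\operatorname{gr}^1W$. Then $\operatorname{gr}W_+$ is $T_{W_0}(M)$, respectively $S_{W_0}(M)$. Filtering by the length of the marked block shows that $M$ is semifree.

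In the associative case, $M\simeq R_+\otimes_{W_0}M\otimes_{W_0}R_+$. The right side is the desuspension of the kernel of the surjection of two-sided bar complexes
$$R_+\otimes\operatorname{Bar}V\otimes R_+\longrightarrow R_+\otimes\operatorname{Bar}R\otimes R_+.$$
These compute $\operatorname{Tor}^{V_+}(R_+,R_+)=k\times S_RL$ and $R_+$, both in total degree $0$. So $H(M)=S^{\ge1}_RL$, placed in degree $1$.

In the commutative case, $W_+$ is a semifree extension of $W_0$ with generators $J[-1]$. It resolves $R_+\to V_+=S_{R_+}(L[-1])$. Hence
$$M\simeq R_+\otimes_{W_0}M=R_+\otimes_{W_+}\Omega^1_{W_+/W_0}$$
computes the relative cotangent complex restricted to $R_+$, which is $L[-1]$.

By (K), $\operatorname{gr}^pW$ has cohomology only in degree $p$. As a graded algebra, $E(B)$ is therefore $T_R(S_R^{\ge1}L)$, respectively $\Lambda_RL$.

Grade $W$ by weight, as in Section 4. Marked blocks have positive weight, so $F$ is finite in each weight. The second part of (12) therefore follows from the first.

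**Step 2: general $V$.** After a coalgebra automorphism, $f$ has no higher components. Split $V=R\oplus I$ as a complex, where $I$ is the kernel of the linear part of $f$. Then $J$ is spanned by the words containing a letter from $I$.

Filter $W$ increasingly by *excess*, the number of letters minus the number of blocks. This filtration is multiplicative, exhaustive and bounded below. The internal differential of $V$ preserves both the excess and the number of marked blocks. The cobar differential and $m_2$ lower the excess by one, and the higher $m_n$ lower it by more.

Consider the convergent spectral sequences of $F^pW$ and of $\operatorname{gr}^pW$. Their first pages, with their differentials, are the corresponding complexes of Step 1 for $H(V)$. This proves (12). The spectral sequence of $\operatorname{gr}^pW$ degenerates at the second page, which lies in a single degree. Thus
$$\operatorname{gr}_{\rm excess}E(B)\cong E(B_0)\tag{13}$$
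as graded algebras, where $B_0$ is the bar or Harrison construction of $\Lambda_RL$.

The differential of $E(B)$ is induced by the part of $d$ that raises the number of marked blocks by one. That part lowers the excess by at least one. Its leading term induces the differential of $E(B_0)$ in (13).

In $W(B_0)$, excess equals weight minus degree. In the commutative case $E(B)$ therefore lies entirely in excess $0$. So it equals $\Lambda_RL$, with $d=0$.

In the associative case, let $N_i\subset N=E(B)^1$ be the part of excess at most $i-1$. Then $N_i/N_{i-1}=S^i_RL$. The idempotent $1\in R$ acts as the identity on the associated graded, hence as the identity on $E(B)$. The quotients $N_i/N_{i-1}$ are projective, so (13) gives $E(B)=T_R(N)$. Since $d$ lowers excess, $d|_R=0$ and $dN_i\subset\sum_{j+l=i}N_jN_l$.

**Step 3: $E(B_0)\cong\Omega(S_RL)$ as dg algebras, in the associative case.** Put $B_1=\operatorname{Bar}\Omega(S_RL)$. By (13), the Koszul map induces an isomorphism $E(B_1)\to E(B_0)$. By Lemma 12, the counit $E(B_1)\to\Omega(S_RL)$ is a quasi-isomorphism.

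Both sides of the counit are tensor algebras over $R$ on bimodules of positive weight, where $S^iL$ has weight $i$. The counit preserves weight. Suppose it is bijective in weights below $w$. Then in weight $w$ it is bijective in degrees at least $2$. Being a quasi-isomorphism, it is also bijective in degree $1$. Induction on $w$ completes the proof. ∎

## 7. Rectification

Now let $X=\operatorname{Bar}C_A\in\mathcal B$, or $X=\operatorname{Harr}T_\pi\in\mathcal L$. For a Koszul object $B\to X$, compose with the projection of $C_A$ onto $A$, respectively of $T_\pi$ onto $R[[\hbar]]$.

This gives a map $f$ as in Section 6, and Proposition 13 applies modulo $\hbar$. Hence (12) holds over $k[[\hbar]]$, and $E(B)$ is topologically free with reduction $E(B/\hbar)$. The complex $\operatorname{Dec}B$ is topologically free because it is a kernel.

**Lemma 14.** The maps $W(B)\leftarrow\operatorname{Dec}B\to E(B)$ are natural quasi-isomorphisms of brace algebras, respectively of dg Gerstenhaber algebras. In the brace case, $u\{v_1,\dots,v_n\}=0$ in $E(B)$ for $n>|u|$.

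*Proof.* In $\operatorname{Harr}T_\pi$, the subspace $J$ is spanned by the words of positive weight. The bracket lowers weight by one, so $J$ is a Lie subalgebra. Its preimage in $B$ is then also a Lie subalgebra. It follows that
$$[F^p,F^q]\subset F^{p+q-1}.$$

In $C_A$, a nonzero brace $u\{v_1,\dots,v_n\}$ has degree at least $\sum|v_i|$. So the words containing a letter of positive degree span a left ideal of $\operatorname{Bar}C_A$. Its preimage $J\subset B$ is then a left ideal. By (W1) and (2), a brace in $W$ replaces $n$ blocks $\langle z_i\rangle$ of $u$ by $\pm z_i\cdot v_i$. Hence
$$F^p\{F^{q_1},\dots,F^{q_n}\}\subset F^{\max(p-n,0)+q_1+\dots+q_n}.\tag{14}$$

In both cases, $W'$ is closed under all operations other than $d$, and $W''$ is an ideal in $W'$ for these operations. The Leibniz rules, including (3), then show that $\operatorname{Dec}B$ is a subalgebra and that $W''+dW''$ is a dg ideal in it. Lemma 12 gives the quasi-isomorphisms.

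Finally, if $n>|u|\ge0$, then (14) places a representative of $u\{v_1,\dots,v_n\}$ in $W''$. ∎

For a brace algebra, the counit $W(\operatorname{Bar}V)\to V$ need not preserve braces. The next lemma shows that the induced map on $E$ does.

**Lemma 15.** If $V$ is of enveloping type over $A$, then $c:E(\operatorname{Bar}V)\to V$ is an isomorphism of brace algebras. If $V\in\mathrm{LBA}(\pi)$, then $c:E(\operatorname{Harr}V)\to V$ is an isomorphism of dg Gerstenhaber algebras.

*Proof.* By Lemma 12, $c$ is a quasi-isomorphism of dg algebras. Modulo $\hbar$ it is an isomorphism: by Lemma 9 in the first case, and because both differentials vanish in the second. So $c$ is an isomorphism. In the second case it preserves brackets, by (W2).

It remains to treat braces. Put $\tau(z)=c\langle z\rangle$ and $\tau(1)=0$. For a word $z'=[b_1|\cdots|b_r]$ with $r\geq1$, we have
$$\tau(zz')=\varepsilon(z)\tau(z')\pm\tau(z)\{b_1,\dots,b_r\}.\tag{15}$$
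The last term vanishes unless $|\tau(z)|\ge r$.

**Vanishing claim.** *If $u\in F^pW$ and $|u|<\max(p,n)$, then $c(u\{v_1,\dots,v_n\})=0$.*

We may take $u$ to be a product of homogeneous blocks. Consider a nonzero term of $c(u\{v_1,\dots,v_n\})$. A block that is not replaced has degree at least $0$, and at least $1$ if it is marked. If $\langle z\rangle$ is replaced by $z\cdot v_i$, then (15) shows that each coproduct factor of $z$ has degree at least $0$. So $|\langle z\rangle|\ge1$. Therefore $|u|\ge\max(p,n)$, which proves the claim.

We now show that
$$c(u\{v\})=c(u)\{c(v)\}\qquad(u\in\operatorname{Dec}^1,\ v\in W),\tag{16}$$
by induction on the number of blocks of $v$.

Suppose $v=\langle z'\rangle$ is one block. In a nonzero term, the replaced block of $u$ has degree $1$. So only the case $r=1$ of (15) contributes, and (16) follows from (2).

Suppose $v=v_1v_2$. Apply $c$ to identity (3) for $u\{v_1,v_2\}$. By the claim, all terms of the form $u\{-,-\}$ disappear. What remains expresses $c(u\{v_1v_2\})$ in terms of $c(u\{v_1\})$, $c(u\{v_2\})$ and $c((du)\{v_1,v_2\})$. Comparing with (3) in $V$, it suffices to show that
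$$c((du)\{v_1,v_2\})=c(du)\{cv_1,cv_2\}.\tag{17}$$

Since $E^2$ is generated by $E^1$, we can write
$$du=\sum u'u''+w+dw',\qquad u',u''\in\operatorname{Dec}^1,\quad w\in F^3W^2,\quad w'\in F^2W^1.$$
By the claim, $c$ kills every expression $w\{\cdots\}$ and $w'\{\cdots\}$. By (3), it then kills $(dw')\{v_1,v_2\}$. By (2), the claim and the induction hypothesis,
$$c((u'u'')\{v_1,v_2\})=\pm\, c(u'\{v_1\})\,c(u''\{v_2\})=c(u'u'')\{cv_1,cv_2\}.$$
This proves (17), and hence (16).

Both $E(\operatorname{Bar}V)$ and $V$ are generated in degrees $0$ and $1$, and both satisfy the vanishing condition for $n>|u|$. By (2), identity (16) therefore implies that $c$ preserves all braces. ∎

Lemma 11 and the anchor $\rho$ define functors
$$i:\mathrm{QUE}(A)\to\mathcal K(\operatorname{Bar}C_A),\quad \mathcal H\mapsto\operatorname{Bar}\Omega\mathcal H,$$
$$i:\mathrm{LBA}(\pi)\to\mathcal K(\operatorname{Harr}T_\pi),\quad V\mapsto\operatorname{Harr}V.$$

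**Theorem 16.** Both functors $i$ are equivalences of categories.

*Proof.* We give the argument for $X=\operatorname{Bar}C_A$, and then indicate the changes for the other case.

**A left inverse.** Let $B\to X$ be Koszul. Then $E(B)^0=A$, and $E(B)/\hbar$ is a PBW algebra. The element $1\in A$ acts on each side by an idempotent congruent to the identity, so it acts as the identity. The multiplication map $T_A(E(B)^1)\to E(B)$ is an isomorphism modulo $\hbar$, hence an isomorphism.

By Lemma 15, there is a brace map
$$E(B)\to E(X)\cong C_A\tag{18}$$
equal to the identity in degree $0$. Since $C_A$ consists of normalized cochains, it follows that $x\{1\}=0$ for $x\in E(B)^1$. Together with Lemma 14, this shows that $E(B)$ is of enveloping type.

By Lemmas 14 and 9, $E$ sends weak equivalences to isomorphisms. So Proposition 10 gives a functor $\mathbf e:\mathcal K(X)\to\mathrm{QUE}(A)$. By Lemma 15, $\mathbf e\, i\cong\mathrm{id}$.

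**The composite $i\,\mathbf e$ is an equivalence.** By (W1) and Lemma 14, there are natural weak equivalences in $\mathcal B$
$$B\longrightarrow\operatorname{Bar}W(B)\longleftarrow\operatorname{Bar}\operatorname{Dec}B\longrightarrow\operatorname{Bar}E(B).$$
The object $X$ is itself Koszul over $X$. So each of these four functors $\Phi$ induces a functor
$$\widetilde\Phi:\mathcal K(X)\to\mathcal K(\Phi X),\qquad (B\to X)\mapsto(\Phi B\to\Phi X).$$
A natural weak equivalence $\eta:\Phi\to\Phi'$ gives an isomorphism $(\eta_X)_*\widetilde\Phi\cong\widetilde\Phi'$. By Lemma 5, $\widetilde\Phi$ is an equivalence if and only if $\widetilde\Phi'$ is.

The first of the four induced functors is the identity, so the last is an equivalence. By the uniqueness in Lemma 11, the map (18) is the canonical one. Hence, under $E(X)\cong C_A$, the last functor is $i\,\mathbf e$.

Both $\mathbf e\, i$ and $i\,\mathbf e$ are equivalences, so $i$ is an equivalence.

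**The classical case.** Here $E(B)^1$ is a topologically free $R[[\hbar]]$-module with projective reduction $L$, so it is isomorphic to $L[[\hbar]]$. By Proposition 13, $E(B)\cong(\Lambda_RL)[[\hbar]]$ and $d\equiv0\pmod\hbar$.

The map $E(B)\to E(X)\cong T_\pi$ is a map of dg Gerstenhaber algebras equal to the identity in degree $0$. It is therefore the anchor, and $E(B)\in\mathrm{LBA}(\pi)$. The functor $E$ inverts weak equivalences because $d\equiv 0\pmod\hbar$. The rest of the argument is unchanged, with $\operatorname{Harr}$ in place of $\operatorname{Bar}$ and (W2) in place of (W1). ∎

## 8. Proof of the main results

*Proof of Theorem 1.* Take the bijection of Proposition 8, and let $\pi$ correspond to $A$. Let $K_\pi\in\mathcal B$ be the object associated with $\operatorname{Harr}T_\pi$. There is a chain of equivalences
$$\mathrm{LBA}(\pi)\simeq\mathcal K(\operatorname{Harr}T_\pi)\simeq\mathcal K(K_\pi)\simeq\mathcal K(\operatorname{Bar}C_A)\simeq\mathrm{QUE}(A).$$
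The outer two are Theorem 16. The second is Proposition 4. The third follows from Proposition 8 and Lemma 5.

Each equivalence commutes, up to natural isomorphism, with the functor $h$. This includes its product, its bracket, its Bockstein and the identification $h^0=R$. At both ends of the chain, $h$ is the classical limit. ∎

*Proof of Corollary 2.* Let $(\Lambda_RL,\delta)$ be a Lie bialgebroid. Then $E=((\Lambda_RL)[[\hbar]],\hbar\delta)$ is a formal Lie bialgebroid, so it lies in $\mathrm{LBA}(\pi)$ for some $\pi$. Choose a star product $A$ corresponding to $\pi$. Then $\mathcal Q(E)$ is a quantum groupoid with classical limit $(\Lambda_RL,\delta)$. For the opposite sign convention in (1), start from $-\hbar\delta$. ∎
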